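# Fully Dynamic Vizing Colorings with Almost Constant Worst-Case Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors. We study how many edges must be recolored to maintain such a coloring as edges are inserted and deleted. For every fixed $\Delta$, we give a deterministic algorithm that recolors at most $2^{2^{2^{O(\log^* n)}}}$ edges in every update. This is asymptotically less than any fixed iterate of the logarithm. The best previous bound was $O(\log n)$, which is optimal for extending an arbitrary partial coloring. A randomized implementation has the same worst-case guarantee and takes expected amortized time $(\log\log n)^{1+o(1)}$.

## 1 Introduction

Vizing's theorem [21] says that $\Delta+1$ colors suffice to properly color the edges of any simple graph of maximum degree $\Delta$. Such a coloring can now be computed in near-linear time [2]. Much less is known about maintaining one in a graph that changes.

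Consider a graph on $n$ vertices that undergoes edge insertions and deletions, and whose degrees never exceed a constant $\Delta$. After each update, the algorithm must hold a proper $(\Delta+1)$-edge-coloring. The ***recourse*** of an update is the number of edges that change color. We want it to be small for every update.

**A warmup: two ways to color a new edge.** With $2\Delta-1$ colors, some color is always free at both ends of a new edge, and nothing is ever recolored.

With $\Delta+1$ colors, one shifts colors along a chain that starts at the new edge. Vizing's chain can have length $\Omega(n)$. Building on work of Grebík and Pikhurko [15], Bernshteyn [4] showed that a chain of length $O(\log^2 n)$ always exists. Christiansen [11] improved this to $O(\log n)$.

The second approach can go no further. Chang, He, Li, Pettie and Uitto [10] constructed colorings of all but one edge whose completion requires $\Omega(\log n)$ changes. A dynamic algorithm, however, chooses its own colorings. *Can it keep away from the hard ones forever, or does Vizing's theorem require logarithmic recourse in the worst case?*

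**Our results.** We show that the hard colorings can be avoided. Our algorithm, the ***Relay Algorithm***, has the following guarantees for every fixed $\Delta$:

- it uses $\Delta+1$ colors and supports both insertions and deletions;
- it is deterministic, so the updates may depend on its past output;
- every update has recourse at most $F(n)=2^{2^{2^{O(\log^* n)}}}$, which is $o(\log^{(k)}n)$ for every fixed $k$;
- and every update takes polynomial time.

Randomization reduces the expected amortized time to $(\log\log n)^{1+o(1)}$ against an oblivious adversary. The recourse bound still holds with certainty.

The palette cannot be made smaller, even for forests, where $\Delta$ colors force logarithmic amortized recourse [16]. Our constants grow very quickly with $\Delta$. We leave open whether that dependence can be made polynomial, and whether the dependence on $n$ can be removed.

**Related work on dynamic edge coloring.** Most dynamic algorithms use a larger palette, either $2\Delta-1$ colors [6] or $(1+\varepsilon)\Delta$ colors [7, 11, 13]. Ghaffari and Peng [14] recently obtained constant update time with $(1+\varepsilon)\Delta$ colors once $\Delta$ exceeds a threshold of order $\tilde O(\varepsilon^{-2})$. Sadeh and Kaplan [19] study recourse as a function of the number of extra colors, and Kaplan, Naori and Sadeh [16] study forests. For $\Delta+1$ colors in general bounded-degree graphs, Bernshteyn and Dhawan [5] find a chain of length $O(\log n)$ in randomized time $O(\log n)$.

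We use several ideas from this literature. Cutting an alternating path at a random place goes back to Duan, He and Zhang [13] and Su and Vu [20]. Continuing from the cut with a second fan, and counting the continuations backwards, are due to Grebík and Pikhurko [15] and Bernshteyn [4].

### 1.1 Outline

Section 2 explains the main ideas, and the appendices contain the proofs. Appendix A solves a dynamic load-balancing problem. Appendix B turns low loads into conflict-free choices. Appendix C uses such choices to color a sparse set of edges. Appendix D assembles the algorithm, and Appendix E proves a lemma about fans.

## 2 Technical Overview

### 2.1 Coloring with Chains That Need Not End

We divide the edges into classes whose members are far apart, and color the classes in turn. Thus the basic task is to extend a partial coloring to a sparse set of uncolored ***sources***.

**Passing an uncolored edge along.** A source can be colored once a certain two-colored path is flipped. If the path is long, we flip only a prefix and uncolor the next edge. That edge asks for another path, and so on. The lower bound of [10] says that this process may have to travel far.

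**Flipping paths that nobody asked for.** A prefix can be flipped whether or not an uncolored edge is waiting for it. We therefore set up ***stations*** throughout the graph. Each station runs a short chain that either finishes or hands its uncolored edge to another station. A station need not know whether a source lies upstream, so every requirement becomes local.

**Keeping the chains apart.** A long path has many places at which it can be cut, but only $O(1)$ cuts can ask for any given path. Random chains therefore spread out quickly. This turns the task into a selection problem in which a random choice almost never causes a conflict.

### 2.2 Maintaining the Choices

**The challenge: repairs that cascade.** Moving one chain may displace several others, and each of these may displace more. We avoid repairs altogether. After every update, we privately compute a fresh solution to a relaxed problem, which asks only that no resource be heavily loaded. Each vertex follows one of these past solutions, chosen to be recent enough to be valid there.

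**Mixing a few solutions.** If each neighborhood follows at most $C$ different solutions, loads grow by a factor of at most $C$. So nearby vertices must round their clocks to nearly the same times.

Each vertex looks at the times of the latest updates at distances $0,1,2,\ldots$ from itself. It rounds one of these times to a multiple of $2^j$. Agreeing on $j$ is the same problem over an exponentially smaller range, and recursion gives $C=2^{O(\log^* n)}$. The passage from numbers to bit positions follows Cole and Vishkin [12]. Bounding a load by a sum over a few past experiments also occurs in proactive resampling [8].

## References

1. N. Alon. The linear arboricity of graphs. *Israel J. Math.*, 1988.
2. S. Assadi, S. Behnezhad, S. Bhattacharya, M. Costa, S. Solomon, T. Zhang. Vizing's theorem in near-linear time. *STOC*, 2025.
3. J. Beck. An algorithmic approach to the Lovász local lemma I. *Random Struct. Algorithms*, 1991.
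4. A. Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. *J. Combin. Theory B*, 2022.
5. A. Bernshteyn, A. Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. arXiv:2303.05408.
6. S. Bhattacharya, D. Chakrabarty, M. Henzinger, D. Nanongkai. Dynamic algorithms for graph coloring. *SODA*, 2018.
7. S. Bhattacharya, M. Costa, N. Panski, S. Solomon. Nibbling at long cycles: dynamic (and static) edge coloring in optimal time. *SODA*, 2024.
8. S. Bhattacharya, T. Saranurak, P. Sukprasert. Simple dynamic spanners with near-optimal recourse against an adaptive adversary. *ESA*, 2022.
9. K. Chandrasekaran, N. Goyal, B. Haeupler. Deterministic algorithms for the Lovász local lemma. *SIAM J. Comput.*, 2013.
10. Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. The complexity of distributed edge coloring with small palettes. *SODA*, 2018.
11. A. B. G. Christiansen. The power of multi-step Vizing chains. *STOC*, 2023.
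12. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Inform. Control*, 1986.
13. R. Duan, H. He, T. Zhang. Dynamic edge coloring with improved approximation. *SODA*, 2019.
14. M. Ghaffari, S. Peng. Constant-time dynamic edge coloring via dynamic splitting and LLL. arXiv:2611.06611.
15. J. Grebík, O. Pikhurko. Measurable versions of Vizing's theorem. *Adv. Math.*, 2020.
16. H. Kaplan, D. Naori, Y. Sadeh. Dynamic edge coloring of forests. arXiv:2605.09711.
17. J. Misra, D. Gries. A constructive proof of Vizing's theorem. *Inform. Process. Lett.*, 1992.
18. R. Moser, G. Tardos. A constructive proof of the general Lovász local lemma. *J. ACM*, 2010.
19. Y. Sadeh, H. Kaplan. Beyond Vizing chains: improved recourse in dynamic edge coloring. arXiv:2602.09497.
20. H.-H. Su, H. T. Vu. Towards the locality of Vizing's theorem. *STOC*, 2019.
21. V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz*, 1964.
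22. D. Willard. Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. *Inform. Process. Lett.*, 1983.

## A Balancing Loads with Local Changes

The vertices are $0,\ldots,n-1$, and the graph is empty at time $0$. Logarithms are binary, and hidden constants depend only on $\Delta$.

**Parameters.** For $M\le4$, put $\rho(M)=0$ and $C(M)=4$. For $M\ge5$, put
$$M'=\lceil\log M\rceil+1,\qquad \rho(M)=2\rho(M')+2,\qquad C(M)=5\,C(M').$$
Let $\ell=\max\{\ell_0,\rho(n),12C(n)\}$, where $\ell_0$ is a sufficiently large constant depending on $\Delta$. Then $\ell=2^{O(\log^* n)}$. In Appendix C, $o(1)$ refers to $\ell\to\infty$.

**Stages and their reach.** The ***centers*** of the update at time $\tau$ are the two ends of the updated edge and the vertex $\tau\bmod n$. The distance from any vertex to the set of centers is the same before and after the update.

The algorithm is a sequence of ***stages***, each of which keeps a record at every vertex. A stage has ***reach*** $r$ if, whenever earlier records change only within distance $x$ of the centers, its own records change only within distance $x+r$. Reaches add along the sequence, so each stage knows its value of $x$.

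Two kinds of stage are immediate.

- A ***local rule*** computes each record as a fixed function of the ball of radius $r$ around the vertex, including vertex names and earlier records. It has reach $r$.
- A ***coloring stage*** is given a graph of degree less than $g$ whose nodes and adjacency lists are stored in the records. It erases the colors of the nodes whose records changed, and recolors them greedily. It maintains a proper $g$-coloring with reach $0$.

Each object below is stored at a ***home*** vertex, along with the names of the objects related to it. An instance is ***local*** if each vertex is home to $2^{O(\ell^3)}$ objects, and related objects have homes within distance $O(\ell^3)$. Every ball of radius $O(\ell^3)$ then contains fewer than $d=2^{\ell^4}$ objects.

**The load problem.** There are ***items*** and ***resources***. Each item has a nonempty list of ***options***, and each option uses a set of resources. An assignment gives each item one option. The ***load*** of a resource is the number of items whose option uses it.

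**Theorem 1.** *Let $\mu\ge\ell^4$. Suppose that, at all times, the instance is local and a uniformly random assignment gives every resource expected load at most $\mu$. Then a deterministic stage of reach $O(\ell^4)$ maintains an assignment with all loads at most $\ell\mu$, in polynomial time per update.*

We use the following form of the local lemma. Suppose that each bad event has probability at most $p$ and shares variables with fewer than $d$ others, where $p(ed)^2\le1$. Then all bad events can be avoided. The expected number of resamplings needed is linear in the number of events [18]. If conditional probabilities of the events are computable in polynomial time, a solution can also be found deterministically in time polynomial in $d$ and the size of the instance [9].

**Lemma 2.** *For any one instance as in Theorem 1, an assignment with all loads at most $6\mu$ can be computed deterministically in polynomial time. It can also be computed in expected time $\mathrm{poly}(d)$ per item.*

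*Proof.* A load is a sum of independent indicators. By a Chernoff bound, it exceeds $6\mu$ with probability at most $2^{-6\mu}\le d^{-6}$. Its conditional distribution can be computed by dynamic programming. Apply the local lemma. ∎

The main step is to choose which past assignment each vertex follows. Write $\rho=\rho(M)$. A ***profile*** is a nondecreasing sequence $f=(f_0,\ldots,f_\rho)$ of nonnegative integers. Profiles $f$ and $g$ ***interleave*** if $f_i\le g_{i+1}$ and $g_i\le f_{i+1}$ for all $i<\rho$.

**Lemma 3.** *There is an efficiently computable function $\lambda_M$ on profiles with two properties.*

- ***The Freshness Property:*** *$f_0\le\lambda_M(f)\le f_\rho$.*
- ***The Few-Values Property:*** *Let $W$ consist of $M$ consecutive integers, and let $g$ be a profile with entries in $W$. On the profiles that have entries in $W$ and interleave with $g$, the function $\lambda_M$ takes at most $C(M)$ values.*

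*Proof.* For $M\le4$, take $\lambda_M(f)=f_0$. Otherwise let $k=\lceil\log M\rceil$, $\rho'=\rho(M')$ and $c=\rho'+1$, so that $\rho=2c$. Let $\nu(z)$ be the largest $j\le k$ for which $2^j$ divides $z$. For $0\le i\le\rho'$, define
$$I_i(f)=[f_{c-1-i},\,f_{c+1+i}],\qquad f'_i=\max\{\nu(z):z\in I_i(f)\}.$$
Then $f'$ is a profile with entries in $\{0,\ldots,k\}$, a set of $M'$ integers. Put $j=\lambda_{M'}(f')$. Since $j\le f'_{\rho'}$, the interval $[f_0,f_\rho]$ contains a multiple of $2^j$. Let $\lambda_M(f)$ be the one nearest to $f_c$, breaking ties downwards. This gives Freshness.

Now suppose that $f$ interleaves with $g$. Then $I_i(f)\subseteq I_{i+1}(g)$ and $I_i(g)\subseteq I_{i+1}(f)$, so $f'$ interleaves with $g'$. By induction, $j$ takes at most $C(M')$ values.

Fix $j$. We claim that $I_0(f)$ contains at most one multiple of $2^j$. For $j=k$, this holds because $|W|\le2^k$. For $j<k$, two consecutive multiples would include a multiple of $2^{j+1}$, contradicting $f'_0\le j$.

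Both $f_c$ and $g_c$ lie in $I_0(f)$, and no multiple of $2^j$ lies strictly between $f_c$ and $\lambda_M(f)$. Hence at most one multiple lies strictly between $g_c$ and $\lambda_M(f)$. This leaves at most five values of $\lambda_M(f)$ for each $j$. ∎

*Proof of Theorem 1.* Choose $r=O(\ell^3)$ so that any two items that can use a common resource have homes within distance $r$. Let $\rho=\rho(n)$.

Every vertex has a ***stamp***, initially $0$. At time $\tau$, give stamp $\tau$ to all vertices within distance $x$ of the centers. These include all vertices whose input changed. Because of the third center, all stamps lie in a window of $n$ consecutive times. Compute an assignment $A_\tau$ for the whole current instance by Lemma 2, and retain the last $n$ such assignments.

For $0\le i\le\rho$, let $f_i(v)$ be the largest stamp within distance $ir$ of $v$. Put $\lambda(v)=\lambda_n(f(v))$. Each item at $v$ takes its option from $A_{\lambda(v)}$. By Freshness, the items at $v$, their options, and the resources that these use have not changed since time $\lambda(v)$.

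Fix a resource, and let $w$ be the home of an item that can use it. The home of every other such item is within distance $r$ of $w$, so its profile interleaves with $f(w)$. These items therefore follow at most $C(n)$ assignments. Each contributes load at most $6\mu$, and $6\mu C(n)\le\ell\mu$.

Finally, a vertex at distance more than $x+\rho r$ from the centers keeps its profile, and hence its options. The reach is $\rho r=O(\ell^4)$. ∎

## B From Low Loads to Conflict-Free Selections

A ***selection instance*** consists of disjoint nonempty ***parts***, whose elements are ***candidates***, and a symmetric ***conflict*** relation between candidates in different parts. A candidate in a part of size $s$ has ***weight*** $1/s$. We want one candidate from each part, with no two in conflict. In the static setting this is an independent transversal, a classical application of the local lemma [1].

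**Theorem 4.** *Suppose that, at all times, the instance is local and the candidates in conflict with any given candidate have total weight at most $\ell^{-30}$. Then $\ell^{O(1)}$ deterministic polynomial-time stages, of total reach $\ell^{O(1)}$, maintain a conflict-free selection.*

*Proof.* Put $m=\ell^{30}$, $g=\ell^6$ and $s=m/g$.

First create $m$ items for each part, whose options are the candidates of that part. The resources are the candidates, and an option uses those with which it conflicts. Expected loads are at most $1$. Apply Theorem 1 with $\mu=\ell^4$, and call an item together with its option a ***pick***. Every part has $m$ picks, and every pick conflicts with at most $\ell^5<g$ others.

Next, maintain a proper $g$-coloring of the conflict graph on the picks. Each part keeps exactly $s$ picks of its most frequent color, with ties broken by a fixed rule. Call this the color of the part.

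Finally, process the colors in $g$ rounds. A kept pick is ***available*** if it conflicts with no selection from an earlier round. We show by induction that every waiting part has at least $s/2$ available picks.

In round $i$, the items are the parts of color $i$, and their options are their available picks. The resources are the parts of later colors. An option uses a part if it conflicts with one of that part's kept picks. At most $sg$ options use a given resource, and each has probability at most $2/s$. So Theorem 1 applies with $\mu=2g$.

The selections of this round have the same color, so they do not conflict with one another. They make at most $2g\ell\cdot g$ picks of any waiting part unavailable. Over all rounds, a part loses at most $2g^3\ell=2\ell^{19}\le s/2$ picks. This completes the induction.

All instances in this proof are local and are built by local rules of radius $O(\ell^3)$. ∎

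## C Coloring a Sparse Set of Edges

Let $\varphi$ be a proper partial coloring with $\Delta+1$ colors. Every vertex ***misses*** at least one color. Some uncolored edges are designated as sources, and each source has a designated endpoint, its ***pivot***.

**Theorem 5.** *Suppose that earlier stages maintain $\varphi$ and a set of sources whose pivots are pairwise more than $\ell^3$ apart. Then $\ell^{O(1)}$ deterministic polynomial-time stages, of total reach $\ell^{O(1)}$, maintain a proper $(\Delta+1)$-coloring of the sources together with the edges colored by $\varphi$.*

**Rays.** If $z$ misses $\alpha$ and $\beta\ne\alpha$, the ***ray*** $(z,\alpha,\beta)$ is the maximal path from $z$ whose edges have colors $\alpha$ and $\beta$ under $\varphi$. Each vertex also has an ***empty ray***, with no edges and no colors. A vertex lies on at most two rays for each pair of colors, and so on at most $(\Delta+1)^2$ rays in all.

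A ray is ***long*** if it has more than $4\ell$ edges, and ***short*** otherwise. The ***head*** of a long ray consists of its first $2\ell$ edges. The head of a short ray is the whole ray. A head has at most $5\ell$ vertices.

Two vertex sets are ***close*** if their distance is at most $3$, and ***far*** otherwise. For rays, these words refer to their heads. Put $K=(\Delta+1)^5$. At most $K$ rays and at most $K$ edges are close to any vertex.

The head of a long ray therefore contains at least $\ell$ edges that are far from its start. The first $\ell$ of them are its ***cuts***, numbered $1,\ldots,\ell$. The pivot of a cut is the endpoint that comes first on the ray.

To ***flip*** a short ray, exchange its two colors on all its edges. To flip a long ray at a cut, uncolor the cut and exchange the colors on the edges before it. An uncolored edge with pivot $u$ is ***fixable*** if it can be properly colored by recoloring only edges at $u$. This depends only on the edges that meet the closed neighborhood $N[u]$.

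The next lemma is a version of Vizing's fan argument [17, 21] and of the second-fan construction in [4, 15]. We prove it in Appendix E.

**Lemma 6.**

*(a) Each source has a **first ray**, starting at its pivot, such that any flip of this ray makes the source fixable.*

*(b) For each long ray $P$ and each cut $e$ of $P$, with pivot $u$, there is a **child** ray $Q$ starting in $N[u]$. Either $P$ and $Q$ have no common color, or their heads are vertex-disjoint. Flipping $P$ at $e$, together with any flip of $Q$, makes $e$ fixable.*

*These rays are determined by local rules of radius $O(\ell)$.*

**Relay systems.** Represent each source by an ***anchor***, whose head is its pivot. Consider a collection consisting of all anchors and some rays, with one cut chosen on each long ray. The ***successor*** of an anchor is its first ray. The successor of a long ray is its child at the chosen cut. Two members are ***consecutive*** if one is the successor of the other.

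The collection is a ***relay system*** if:

- it contains the successors of its members, and no two members have the same successor;
- following successors creates no cycle of length at most three;
- and any two members that are not consecutive are far.

A ray in the system need not have a predecessor.

**Lemma 7.** *Given a relay system, a local rule of radius $O(\ell)$ produces the coloring required by Theorem 5.*

*Proof.* Any two rays in the system have disjoint colors or vertex-disjoint heads. Once the chosen cuts are uncolored, each portion to be flipped is a whole component of its two-colored subgraph. It remains so when the other portions are flipped. Flipping all the rays therefore gives a proper partial coloring.

Let $P$ be an anchor or a long ray, with pivot $u$ and successor $Q$. A third member whose head meets $N[u]$ would be close to both $P$ and $Q$. It would have to precede $P$ and succeed $Q$, forming a cycle of length three. Thus only $P$ and $Q$ affect the edges that meet $N[u]$. By Lemma 6, the source or cut at $u$ is fixable.

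Suppose that the pivots of two members were within distance $2$. The members would be consecutive, and the later pivot would be within distance $3$ of the start of its ray. The definition of a cut excludes this. So the pivots have disjoint closed neighborhoods, and all sources and cuts can be fixed at once. ∎

We construct a relay system using two selection instances.

**Walks.** A ray $P_0$ and a word $w\in[\ell]^k$ define a ***$k$-step walk***. If $P_{i-1}$ is long, then $P_i$ is its child at cut $w_i$. The walk stops at its first short ray, in which case it is ***closed***. Otherwise it is ***open*** and ends with the long ray $P_k$. A sequence of rays and anchors is ***clean*** if any two entries that are not next to each other are far.

The head of $P_i$ lies within distance $2\ell i+4\ell$ of the start of $P_0$. Put
$$\theta=K/\ell,\qquad t=\lceil\ell/\sqrt{\log\ell}\,\rceil,\qquad R=400\ell.$$
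Then $t=o(\ell)$, so the heads in a walk of at most $3t$ steps contain at most $\ell^2$ vertices and lie within distance $\ell^2$ of its start. Moreover,
$$2^{O(\ell)}\,(K^2/\ell)^t\le\ell^{-200}.\tag{1}$$

**Lemma 8.** *For any ray $Q$, at most $K^i$ pairs $(P_0,w)$ with $w\in[\ell]^i$ have $P_i=Q$. A random walk of at most $3t$ steps from any ray is clean with probability $1-o(1)$.*

*Proof.* If $Q$ is the child of $P$, the pivot lies on $P$ within distance $1$ of the start of $Q$. The pivot determines the cut. So there are at most $K$ choices for $P$ and its cut, and the first claim follows by induction.

At most $5\ell K$ rays are close to $P_i$. Given $P_i$, each of them equals $P_{i+j}$ with probability at most $\theta^j$. The walk therefore fails to be clean with probability at most
$$3t\cdot5\ell K\sum_{j\ge2}\theta^j\le30tK^3/\ell=o(1).\qquad∎$$

**The first selection: placing stations.** An open $t$-step walk $U$ is ***promising*** if extending it by $2t$ random letters gives a clean walk with probability at least $0.9$. Each promising walk is a part. Its candidates are its extensions by $t$ letters that satisfy two conditions:

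1. Extending by a further $t$ random letters gives a clean walk with probability at least $1/2$. In particular, the candidate is clean.
2. If the candidate is open, its last ray starts more than $R$ from every source pivot.

Two candidates in different parts conflict if both are open and their last rays start within distance $R$ of each other.

**Lemma 9.** *This instance satisfies the hypothesis of Theorem 4.*

*Proof.* By Markov's inequality, condition 1 fails for at most a fifth of the extensions. At most one source is near enough to matter in condition 2, and $2^{O(\ell)}$ rays start within distance $R$ of its pivot. By Lemma 8 and (1), condition 2 fails with probability $2^{O(\ell)}\theta^t=o(1)$. So the parts are nonempty, and each candidate has weight at most $2\ell^{-t}$.

By Lemma 8, a candidate conflicts with at most $2^{O(\ell)}K^{2t}$ others. Inequality (1) bounds their weight. Store each walk at its start. The instance is then local, and is built by a local rule of radius $O(\ell^2)$. ∎

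For a promising walk $U$, let $\overline U$ be its selected extension. For a closed $t$-step walk, put $\overline U=U$. We call these walks ***routes***.

A ***station*** is a source or an open route. Each station $S$ has a ***history*** $H(S)$ that ends in a ray $P(S)$. The history of a source is its anchor followed by its first ray. The history of an open route is its sequence of rays. The construction guarantees the following.

- **The Separation Property:** For distinct stations $S$ and $S'$, the rays $P(S)$ and $P(S')$ start more than $R$ apart.

The ***zone*** $Z(S)$ is the union of the heads of all rays reachable from $P(S)$ in fewer than $50$ steps. It has at most $10\ell^{50}$ vertices, all within distance $102\ell$ of the start of $P(S)$. By Separation, distinct zones are far. Also, in a walk from $P(S)$, only rays of index at least $100$ can be close to the zone of another station.

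For a station $S$ and a word $w\in[\ell]^t$, let $U(S,w)$ be the corresponding walk from $P(S)$.

**Lemma 10.** *Fix a vertex $v$ and $1\le j\le100$. At most $3K\theta^j\ell^t$ pairs $(S,w)$ have a route $\overline{U(S,w)}$ in which some ray of index at least $j$ is close to $v$.*

*Proof.* Distinct stations have distinct rays $P(S)$. By Lemma 8, an index $i\le t$ accounts for at most $K\cdot K^i\ell^{t-i}$ pairs. For $i>t$, the starting ray and the first $i$ letters of the route determine $(S,w)$, so index $i$ accounts for at most $K\cdot K^i$ pairs. The total is at most $2K\theta^j\ell^t+2K^{2t+1}$. Now use (1). ∎

**The second selection: connecting stations.** Each station $S$ is a part. Its candidates are the words $w\in[\ell]^t$ for which $U=U(S,w)$ satisfies three conditions:

- **(a)** $U$ is closed or promising.
- **(b)** The sequence $H(S)$ continued by $\overline U$, with the shared ray $P(S)$ written once, is clean.
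- **(c)** No ray of $\overline U$ is close to the zone of a source other than $S$.

If the route of a candidate $q$ is open, that route is itself a station, the ***target*** $T(q)$. A target determines its starting ray and its word, so distinct candidates have distinct targets.

The ***body*** of $q$ consists of the rays of its route, omitting the last ray if the route is open. The rays of index less than $50$ form its ***front***, which lies in $Z(S)$. The rest of the body is its ***tail***.

Candidates $q$ at $S$ and $q'$ at $S'\ne S$ conflict in any of these cases:

- **(i)** Their tails are close.
- **(ii)** $T(q)$ exists and differs from $S'$, and its zone is close to the tail of $q'$.
- **(iii)** $T(q')$ exists and differs from $S$, and its zone is close to the tail of $q$.

**Lemma 11.** *This instance satisfies the hypothesis of Theorem 4.*

*Proof.* Choose $w$ at random. By Lemma 8 and Markov's inequality, (a) fails with probability $o(1)$.

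For (b), first consider $H(S)$ continued by $U$. If $S$ is a route, this is clean with probability at least $1/2$, by condition 1. If $S$ is a source, it is clean with probability $1-o(1)$: Lemma 8 handles $U$, and a ray of positive index is close to the anchor with probability at most $2K\theta$.

When $U$ is promising, $\overline U$ is itself clean. The only other way for (b) to fail is that a ray of index greater than $t$ is close to $H(S)$. By Lemma 10, this has probability at most $\ell^2\cdot3K\theta^{100}=o(1)$.

At most one source is near enough to matter in (c). So (c) fails with probability at most $10\ell^{50}\cdot3K\theta^{100}=o(1)$. Altogether at least a third of the words are candidates, and each has weight at most $3\ell^{-t}$.

Fix a candidate $q$. By Lemma 10, its conflicts of type (i) have weight at most
$$\ell^2\cdot9K\theta^{50}=O(\ell^{-48}).$$
In type (ii), the offending ray of $q'$ has index at least $100$. These conflicts have weight at most
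$$10\ell^{50}\cdot9K\theta^{100}=O(\ell^{-50}).$$
For type (iii), Lemma 8 shows that a vertex is close to at most $2K^{50}$ zones, and each station is the target of at most one candidate. These conflicts have weight at most $\ell^2\cdot2K^{50}\cdot3\ell^{-t}$. The three bounds sum to less than $\ell^{-30}$.

Store $S$ and its candidates at the start of $P(S)$. The instance is local, and is built from the first selection by a local rule of radius $O(\ell^2)$. ∎

*Proof of Theorem 5.* Maintain both selections by Theorem 4, and let $q(S)$ be the candidate selected at $S$. Call a station ***live*** if it is a source or the target of a selected candidate. Take all anchors, and the bodies of $q(S)$ for all live $S$, with the cuts given by their routes. We show that this is a relay system.

The last ray in the body of an open route is succeeded by the first ray of its target, which is live. Distinct candidates have distinct targets, so each entry has at most one predecessor. A cycle must traverse the whole body of an open route, which has $2t>3$ rays.

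It remains to show that nonconsecutive entries are far. An anchor is far from the other anchors. By (b) and (c), it is also far from every ray in the collection except its successor. For two rays in one body, use (b).

Now take rays in the bodies of $q(S)$ and $q(S')$, with $S\ne S'$. If $T(q(S))=S'$, both bodies occur in order in the sequence that (b) makes clean for $q(S')$. The case $T(q(S'))=S$ is symmetric.

Otherwise, the two fronts are far by Separation, and the two tails are far by (i). Consider the tail of $q(S)$ and the front of $q(S')$. If $S'$ is a source, they are far by (c). If not, then $S'=T(q(S''))$ for some $S''\ne S$. They are then far because $q(S)$ and $q(S'')$ have no conflict of type (iii). The remaining pair is symmetric.

The collection is determined locally by the two selections, so Lemma 7 completes the proof. ∎

## D The Relay Algorithm and Its Running Time

**Theorem 12.** *For every fixed $\Delta$, the Relay Algorithm deterministically maintains a proper $(\Delta+1)$-edge-coloring of an $n$-vertex simple graph of maximum degree at most $\Delta$ under edge insertions and deletions. Every update takes polynomial time and recolors at most $2^{2^{2^{O(\log^* n)}}}$ edges.*

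*Proof.* Let the pivot of each edge be its smaller endpoint. Join two edges if their pivots are within distance $\ell^3$. A local rule and a coloring stage maintain a proper coloring of this auxiliary graph with $J=2^{O(\ell^3)}$ classes.

Start with the empty coloring $\varphi_0$. For $j=1,\ldots,J$, obtain $\varphi_j$ from $\varphi_{j-1}$ by Theorem 5, using class $j$ as the sources. The output is $\varphi_J$.

The total reach is $D=J\ell^{O(1)}=2^{O(\ell^3)}$. Colors change only within distance $D$ of the three centers. The recourse is therefore at most
$$3(\Delta+1)^{D+1}=2^{2^{O(\ell^3)}}=2^{2^{2^{O(\log^* n)}}}.$$
There are $2^{O(\ell^3)}=n^{o(1)}$ stages, and each takes polynomial time. ∎

The only expensive step is computing the private assignments $A_\tau$ in Theorem 1. We now maintain these more quickly, using the two-phase method of Beck [3].

**Theorem 13.** *The Relay Algorithm has a randomized implementation that always meets the recourse bound of Theorem 12. After $n^{1+o(1)}$ time for initialization, it handles any fixed sequence of polynomially many updates in expected amortized time $(\log\log n)^{1+o(1)}$.*

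*Proof.* Consider one use of Theorem 1, with $x$ and $r$ as in its proof. Its input depends only on the updates and on the random bits of earlier stages. Condition on those bits.

Whenever a vertex is stamped, give each of its items a fresh random option. A resource is ***bad*** if these options give it load above $6\mu$. An item is ***displaced*** if its random option uses a bad resource. Join two displaced items if they can use a common resource.

Define $A_\tau$ by solving each component of displaced items with Lemma 2, and leaving the other items at their random options. All loads are at most $12\mu$. Since $\ell\ge12C(n)$, Theorem 1 and the recourse bound continue to hold for every outcome of the random bits.

An item is displaced with probability at most $d\cdot d^{-6}$. This event depends only on items within distance $r$. Suppose that the component of a given item has more than $jd$ items. Take a maximal subset, containing the given item, whose homes are pairwise more than $2r$ apart. It has at least $j$ items, and it is connected when homes within distance $5r$ are joined. The displacement events of its items are independent.

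There are at most $(ed)^j$ connected sets of $j$ items that contain the given item. The probability of so large a component is therefore at most $(e/d^4)^j$. Hence the expected size of the component is $O(d)$.

An update changes which items are displaced only within distance $x+r$ of the centers. A component with no item within distance $x+2r$ is unchanged, and keeps its solution. Solving the other components takes expected time $2^{2^{O(\ell^3)}}$.

We do not store each $A_\tau$ in full. Each item records the times since its last stamp at which its private option changed. Reading its option in $A_{\lambda(v)}$ is a predecessor search in a polynomial universe. Searches and insertions take $O(\log\log n)$ expected amortized time, using the structure of [22] with dynamic hashing.

All other work is confined to distance $O(D)$ from the centers. Summing over the stages gives expected amortized time
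$$2^{2^{O(\ell^3)}}\log\log n=(\log\log n)^{1+o(1)}.\qquad∎$$

## E Proof of Lemma 6

We begin with (b). Let $P$ have colors $\alpha$ and $\beta$, named so that the cut $e=uv$ has color $\beta$. Let $\psi$ be the coloring after flipping $P$ at $e$. Then $u$ misses $\alpha$ in $\psi$.

Both $u$ and $v$ are interior to $P$, so each misses a color outside $\{\alpha,\beta\}$. Since $e$ is far from the start of $P$, every neighbor of $u$ other than $v$ misses the same colors in $\varphi$ and $\psi$.

We grow a ***fan*** of distinct neighbors $y_0=v,y_1,\ldots$ of $u$. For each $y_i$ we choose the smallest missing color $c_i\notin\{\alpha,\beta\}$, and we require $\psi(uy_{i+1})=c_i$. To ***rotate up to*** $y_k$, give $uy_i$ the color of $uy_{i+1}$ for every $i<k$. This leaves $uy_k$ uncolored. The fan stops in one of three ways.

**Case 1: $u$ misses $c_i$, or a newly added $y_i$ misses $\alpha$.** Rotate up to $y_i$ and give $uy_i$ the common missing color. The edge $e$ is already fixable, so let $Q$ be the empty ray at $u$.

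**Case 2: a newly added $y_i$, with $i\ge1$, misses $\beta$ but not $\alpha$.** Let $Q$ be the ray $(y_i,\beta,\alpha)$ of $\varphi$. It has a different start from $P$, so it is either vertex-disjoint from $P$ or the reversal of $P$. Since $P$ has more than $4\ell$ edges, the heads are disjoint in both cases.

After any flip of $Q$, both $y_i$ and $u$ miss $\alpha$. The colors $c_0,\ldots,c_{i-1}$ are unaffected. Rotate up to $y_i$ and color $uy_i$ with $\alpha$.

**Case 3: $c_i=c_j$ for some $j<i$.** Write $\delta=c_i$, and let $\gamma\notin\{\alpha,\beta\}$ be the smallest such color missing at $u$. Let $Q=(u,\gamma,\delta)$. This ray shares no color with $P$, and is the same in $\varphi$ and $\psi$.

After any flip of $Q$, the edge $uy_{j+1}$ has color $\gamma$ and $u$ misses $\delta$. Cuts of $Q$ are far from $u$. So a neighbor of $u$ changes its missing colors only if $Q$ is short and ends there. The colors $c_k$ with $k\ne i,j$ lie outside $\{\gamma,\delta\}$ and are unaffected.

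If $y_j$ still misses $\delta$, rotate up to $y_j$ and color $uy_j$ with $\delta$. Otherwise $Q$ ends at $y_j$, which now misses $\gamma$, the new color of $uy_{j+1}$. In that case $y_i$ still misses $\delta$. Rotate up to $y_i$ and color $uy_i$ with $\delta$.

Since $u$ has at most $\Delta$ neighbors, one of the three cases occurs. This proves (b).

For (a), let $e=uv$ be the source, with pivot $u$, and take $\psi=\varphi$. Run the same construction with every reference to $\alpha$ and $\beta$ omitted. Only Cases 1 and 3 arise, and both give a ray starting at $u$. ∎
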